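\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\lcd}{\operatorname{lcd}}
\newcommand{\IC}{\operatorname{IC}}

\title{A Lefschetz theorem for Gorenstein singularities and vanishing cycles of degree $2$ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  \noindent
  We extend the rational form of Hamm's connectivity theorem from complete
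  intersections to Gorenstein singularities of dimension $n$ and codimension
  $c\geq 2$ with arbitrary singular locus: the link is rationally acyclic up to
  degree $k$ whenever $k+\lfloor k/2\rfloor(c-2)\leq n-2$. For Gorenstein rings
  this improves the Huneke-Lyubeznik bound on the local cohomological dimension,
  passes the range of the Barth-Larsen theorem, and extends Grothendieck's
  factoriality theorem. It follows that a smoothing of an isolated
  Cohen-Macaulay singularity of dimension $d>c$ has $b_2\neq 0$ exactly when
  $d=c+1$ and the singularity is not Gorenstein.
\end{abstract}

\vspace{0.5cm}
The Milnor fiber of an isolated complete intersection singularity has vanishing
cycles only in the middle degree. M. Zach \cite{Zach16} proved that for
Cohen-Macaulay threefolds of codimension $2$ and type $2$ there is one more, in
degree $2$, and traced it to the Hilbert-Burch matrix. In higher codimension
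there is in general no such matrix. It is natural to ask what governs the cycles
below the middle degree there, and how much of the behaviour of complete
intersections survives.

We show that the last term of the free resolution controls these cycles, without
any structure theorem for the equations. The main result is theorem
\ref{thm:Main}. It covers Gorenstein singularities of every codimension and
Cohen-Macaulay singularities of every type in even codimension, and it makes no
assumption on the singular locus. For isolated Cohen-Macaulay singularities whose
dimension exceeds the codimension it decides when the special cycle of degree $2$
exists, see theorem \ref{thm:Vertical}. The proof plays two estimates for the
Hodge filtration on local cohomology against each other. One comes from short
complexes approximating the powers of the ideal, the other from Hodge symmetry.

Section 1 collects the background, states the results and explains the idea on
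two examples. The short complexes are constructed in section 2. In section 3 we
combine them with Hodge theory, prove the main theorem and its consequences, and
discuss to what extent the bounds are sharp.

\section{Background and tools}

By a singularity $(X,0)\subset (V,0)$ we mean the germ at a closed point of a
closed subscheme $X$ of a smooth complex variety $V$. It need not be reduced. By
Artin's algebraization theorem \cite{Artin} this includes all isolated
singularities of complex analytic spaces. We write
\[
  N=\dim V,\qquad n=\dim (X,0),\qquad c=N-n,
\]
and let $I\subset\OO_V$ be the ideal of $X$ and $W=V\setminus X$ the complement.
The variety $V$ is replaced by a smaller affine neighborhood of $0$ whenever
necessary. For a small analytic ball $B$ around $0$ we denote by
$K=X\cap\partial B$ the \textit{link} and by
$U=(X\cap \mathring B)\setminus\{0\}$ the punctured neighborhood. These two
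spaces are homotopy equivalent.

\begin{definition}
  The singularity $(X,0)$ is Cohen-Macaulay if the minimal free resolution of
  $\OO_{X,0}$ over $\OO_{V,0}$ has length $c$:
  \begin{equation}
    F:\qquad 0\to F_c\to F_{c-1}\to\cdots\to F_1\to F_0=\OO_{V,0}.
    \label{eqn:Resolution}
  \end{equation}
  Its type $t$ is the rank of $F_c$. It is Gorenstein if $t=1$.
\end{definition}

The type is also the minimal number of generators of the canonical module
$\omega_X$. For $c=2$ it is the number of columns of the $(t+1)\times t$
Hilbert-Burch matrix, and in this codimension the Gorenstein singularities are
the complete intersections.

A \textit{smoothing} of an isolated singularity $(X_0,0)$ is a flat map
$f:(X,0)\to(\CC,0)$ with special fiber $X_0$ and smooth nearby fibers. Its
\textit{Milnor fiber} is $X_\varepsilon=f^{-1}(\varepsilon)\cap B$. If $X_0$ is
Cohen-Macaulay of codimension $c$ and type $t$, then so is the total space $X$,
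and $X$ is smooth away from $0$. A minimal set of generators of $\omega_X$ then
defines a map
\begin{equation}
  L: X_\varepsilon\to\PP^{t-1},\qquad L^*\OO(1)\cong\omega_{X_\varepsilon}.
  \label{eqn:L}
\end{equation}
For $c=t=2$ this is the map considered in \cite{Zach16}. Following that paper, we
call a $2$-cycle \textit{vertical} if $L^*\OO(1)$ has nonzero degree on it.

\subsection{Local cohomology and its Hodge filtration}
\label{subsec:Tools}

Put $\HH^q=\HH^q_X(\OO_V)$. The \textit{local cohomological dimension}
$\lcd(X,0)$ is the largest $q$ for which $\HH^q$ is nonzero at $0$. It has a
topological meaning. By Ogus \cite{Ogus}, in the formulation with the perverse
$t$-structure recalled in \cite{ParkPopa}, we have near $0$
\begin{equation}
  \lcd(X,0)\leq N-s \quad\Longleftrightarrow\quad \QQ_X\in{}^pD^{\geq s}.
  \label{eqn:Ogus}
\end{equation}

Let $i:X\to V$ and $j:W\to V$ be the inclusions. The sheaf $\HH^q$ underlies the
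mixed Hodge module $H^q(i_*i^!\QQ^H_V[N])$ of M. Saito \cite{Saito}. It therefore
carries a Hodge filtration, which we denote by $\mathrm F_p\HH^q$. We index
filtrations as for left $\DD$-modules, so that the one on $\OO_V$ starts at
$p=0$.

Musta\c t\u a and Popa \cite{MP} describe this filtration as follows. Let
$\pi:Y\to V$ be a log resolution of $(V,X)$ which is an isomorphism over $W$, and
let $E=\pi^{-1}(X)_{\rm red}$. There is a complex of right $\pi^{-1}\DD_V$-modules
\begin{equation}
  A:\qquad \pi^*\DD_V\to\Omega^1_Y(\log E)\otimes\pi^*\DD_V\to\cdots\to
  \Omega^N_Y(\log E)\otimes\pi^*\DD_V
  \label{eqn:A}
\end{equation}
in degrees $-N,\dots,0$, and restriction to $W$ identifies $R\pi_*A$ with
$Rj_*\omega_W$. Let $A_p\subset A$ be the subcomplex with
$\Omega_Y^{N-r}(\log E)\otimes\pi^*\mathrm F_{p-r}\DD_V$ in degree $-r$, where
$\DD_V$ is filtered by order. Then for $q\geq 2$
\begin{equation}
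  \omega_V\otimes \mathrm F_p\HH^q=
  \operatorname{im}\bigl(R^{q-1}\pi_*A_p\to R^{q-1}j_*\omega_W\bigr).
  \label{eqn:HodgeFiltration}
\end{equation}
In particular $\mathrm F_p\HH^q=0$ for $p<0$.

\subsection{Earlier results and the main theorem}

Hamm \cite{Hamm} showed that the link of a complete intersection is
$(n-2)$-connected. For other singularities there are two kinds of general
results.

The first kind concerns isolated singularities. A smooth projective variety of
dimension $d$ and codimension $c$ has the cohomology of projective space up to
degree $d-c$, and its Picard group is generated by $\OO(1)$ if $d\geq c+2$. This
is due to Barth \cite{Barth} and Larsen \cite{Larsen}. Local versions for the
Picard group, in the corresponding range $n\geq c+3$, are due to Ogus and
Hartshorne \cite{Ogus}, \cite{HO}. For a smoothing of an isolated singularity of
dimension $d$, Greuel and Steenbrink \cite{GS} proved
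\begin{equation}
  b_k(X_\varepsilon)=0\qquad\textnormal{for }0<k\leq d-c.
  \label{eqn:GS}
\end{equation}
The cycle of \cite{Zach16} lives in the first degree outside this range. For
determinantal singularities the cycles below the middle degree were later reduced
to those of linear sections of the generic determinantal varieties
\cite{Zach18}.

The second kind allows any singular locus. For $X$ of pure codimension $c$,
Faltings \cite{Faltings} proved $\lcd(X,0)\leq N-\lfloor (N-1)/c\rfloor$. For
normal $X$, Huneke and Lyubeznik \cite{HL} obtained
\begin{equation}
  \lcd(X,0)\leq N-\Bigl\lfloor\frac{N}{c+1}\Bigr\rfloor
  -\Bigl\lfloor\frac{N-1}{c+1}\Bigr\rfloor .
  \label{eqn:HL}
\end{equation}
Varbaro \cite{Varbaro} and Dao and Takagi \cite{DT} showed that depth at least
$3$ implies $\lcd(X,0)\leq N-3$. The analogue for depth $4$ is false, and the
total spaces of the smoothings in \cite{Zach16} are counterexamples.

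None of these bounds takes the type into account. Ours does.

\begin{theorem}{(Main theorem)}
  Let $(X,0)$ be a Cohen-Macaulay singularity of dimension $n$, codimension
  $c\geq2$ and type $t$, with arbitrary singular locus. Assume that $t=1$ or that
  $c$ is even. For an integer $k\geq0$ put $p=\lfloor k/2\rfloor$ and
  \[
    e=\begin{cases}
      0 & \textnormal{if $c$ and $p$ are both odd,}\\
      \min\{p+1,t\} & \textnormal{otherwise.}
    \end{cases}
  \]
  If
  \begin{equation}
    k+p\,(c-2)+e<n,
    \label{eqn:Condition}
  \end{equation}
  then $\lcd(X,0)\leq N-k-2$, and $\tilde H^r(K;\QQ)=0$ for all $r\leq k$.
  \label{thm:Main}
\end{theorem}

For $c=2$ and $t=1$ the condition reads $k\leq n-2$, which is Hamm's range. For
Gorenstein singularities in general we get the following closed formula.

\begin{corollary}
  A Gorenstein singularity with $n\geq 2$ and $c\geq2$ satisfies
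  \[
    \lcd(X,0)\leq N-1-\Bigl\lfloor\frac{N-2}{c}\Bigr\rfloor
    -\Bigl\lfloor\frac{N-3}{c}\Bigr\rfloor .
  \]
  \label{cor:lcd}
\end{corollary}

\noindent
This does not require normality, and for fixed $c$ the gain over (\ref{eqn:HL})
grows linearly with $N$. The theorem passes to Milnor fibers of arbitrary
functions.

\begin{corollary}
  Let $(X,0)$ and $k$ satisfy the assumptions of theorem \ref{thm:Main}. Let
  $f:(X,0)\to(\CC,0)$ be holomorphic with a stratified critical locus of
  dimension at most $\sigma\geq 0$. Then the Milnor fiber of $f$ has no reduced
  rational cohomology in degrees $\leq k-\sigma$.
  \label{cor:Functions}
\end{corollary}

In degrees $2$ and $3$ the theorem goes beyond the Barth-Larsen range even for
isolated singularities. Grothendieck \cite[XI]{SGA2} proved Samuel's conjecture
that a complete intersection which is factorial in codimension $3$ is factorial.
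For Gorenstein varieties the statement becomes the following.

\begin{corollary}
  Let $c\geq 2$.
  \begin{enumerate}
    \item Let $(X,0)$ be Gorenstein of codimension $c$. If $n\geq c+2$, or if $c$
      is odd and $n\geq c+1$, then $\Pic(U)$ is finite. If $X$ is normal and
      $n\geq c+2$, then $\Pic(U)=0$.
    \item A normal Gorenstein subvariety of codimension $c$ in a smooth variety
      is locally factorial if it is so at all points of codimension $\leq c+1$.
    \item Let $Z\subset\PP^{d+c}$ be a smooth variety of dimension $d$ with
      Gorenstein homogeneous coordinate ring. If $d\geq c+1$, then
      $\Pic(Z)=\ZZ\cdot\OO_Z(1)$. If $c$ is odd and $d\geq c$, then $b_2(Z)=1$.
  \end{enumerate}
  \label{cor:Factorial}
\end{corollary}

Finally we can say exactly when there is a vanishing cycle of degree $2$.

\begin{theorem}
  Let $X_\varepsilon$ be the Milnor fiber of any smoothing of an isolated
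  Cohen-Macaulay singularity $(X_0,0)\subset(\CC^{d+c},0)$ of dimension $d$,
  codimension $c\geq 2$ and type $t$.
  \begin{enumerate}
    \item If $d=c+1$ and $t\geq2$, then $X_\varepsilon$ carries a vertical
      $2$-cycle. In all other cases with $d>c$ we have
      $H^2(X_\varepsilon;\ZZ)=0$.
    \item Let $t=1$ and $k\in\{2,3\}$. Then $b_k(X_\varepsilon)=0$ if
      $k\leq d-c+1$, and for odd $c$ even if $k\leq d-c+2$.
  \end{enumerate}
  \label{thm:Vertical}
\end{theorem}

\noindent
The new part of this theorem is the vanishing for $t=1$. The existence of the
vertical cycle for $t\geq 2$ follows from classical arguments, which we include.

\subsection{Two examples and the plan of the proof}

Let $X\subset\CC^6$ be defined by the maximal minors of a generic $3\times2$
matrix, so that $c=t=2$. It is the cone over $\PP^1\times\PP^2$ and the total
space of the simplest smoothing of a threefold in \cite{Zach16}. We have
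$H^2(K;\QQ)=\QQ$, and this class corresponds to $\HH^3\neq0$. Because it has Hodge
type $(1,1)$, already $\mathrm F_1\HH^3$ is nonzero, and we will see that
$\mathrm F_1$ is detected by the square of the ideal. Now $I^2$ is resolved by the
symmetric square
\[
  0\to\Lambda^2F_2\to F_2\otimes F_1\to \Sym^2F_1
\]
of the resolution of $I$. Only the leftmost term can contribute to $\HH^3$. So the
special cycle owes its existence to $\Lambda^2F_2\neq0$. For $t=1$ this term
vanishes, and the same happens to $\Lambda^2F_c$ in every even codimension.

For odd $c$ the last term of the symmetric square is $\Sym^2F_c$, which never
vanishes. Take for instance the Pfaffians of a generic skew-symmetric $5\times5$
matrix, where $c=3$ and $t=1$. The symmetric square of the resolution of $I$ has
length $4$. But $I^2$ has the much shorter resolution
\[
  0\to\Lambda^2F_2\to (F_2\otimes F_1)/\eta\to\Sym^2F_1,
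\]
in which $\eta$ is the trace element of the duality $F_2\cong F_1^*$, see
\cite{BoffiSanchez}, \cite{KU}. The module $F_3$ has disappeared from it. We will
imitate this in every odd codimension. The resulting complexes are not
resolutions in general, but we only need them to be exact away from $X$.

\vspace{0.5cm}
\noindent
\textit{Step I: Approximate the powers of the ideal.}
In section \ref{sec:Complexes} we construct, for every $m$, a free complex of
length about $m(c-2)$ which maps to $I^m$ and resolves $\OO_W$ over $W$. The
tensor power of the resolution of $I$ would have length $m(c-1)$.

\vspace{0.5cm}
\noindent
\textit{Step II: The Hodge filtration starts late.}
Such a complex for $m=p+1$ forces $\mathrm F_p\HH^q=0$ as soon as $q-1$ exceeds
its length. This is lemma \ref{lem:Late}.

\vspace{0.5cm}
\noindent
\textit{Step III: The Hodge filtration starts early.}
If $q=N-k-1>c$ and $\HH^q\neq 0$, then a bound for the weights and Hodge symmetry
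give $\mathrm F_p\HH^q\neq0$ for $p=\lfloor k/2\rfloor$. This is lemma
\ref{lem:Early}. Under (\ref{eqn:Condition}) the two conclusions contradict each
other.

\section{Short approximations of powers of ideals}
\label{sec:Complexes}

\begin{definition}
  An $m$-approximation of $I$ of length $\lambda$ is a complex
  \[
    S:\qquad 0\to S_\lambda\to\cdots\to S_1\to S_0
  \]
  of free $\OO_V$-modules of finite rank together with a chain map $S\to\OO_V$
  which has its image in $I^m$ and is a quasi-isomorphism over $W$.
\end{definition}

\noindent
We allow $S_\lambda=0$. The tensor product of an $m$-approximation and an
$m'$-approximation is an $(m+m')$-approximation, and the lengths add up. The goal
of this section is the following.

\begin{theorem}
  Let $(X,0)$ be Cohen-Macaulay of codimension $c\geq2$ and type $t$, and let
  $m\geq1$. Near $0$ the ideal $I$ has an $m$-approximation of length
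  \[
    \begin{array}{ll}
      m(c-2)+\min\{m,t\} & \textnormal{if $c$ is even,}\\
      m(c-2)+1 & \textnormal{if $t=1$, $c$ is odd and $m$ is odd,}\\
      m(c-2) & \textnormal{if $t=1$, $c$ is odd and $m$ is even.}
    \end{array}
  \]
  \label{thm:Approximations}
\end{theorem}

We extend (\ref{eqn:Resolution}) to a resolution of $\OO_X$ on $V$ and denote its
differential by $\partial$. Let $P$ be the resolution of $I$ obtained from it:
\[
  P_r=F_{r+1}\qquad\textnormal{for } 0\leq r\leq c-1,
\]
with the same differential. The augmentation $\alpha:P_0\to\OO_V$ is the first
map of $F$. It makes $P$ a $1$-approximation of length $c-1$.

For a bounded complex $C$ of free modules, $\Sym C=\bigoplus_m\Sym^mC$ denotes the
free graded commutative differential algebra on $C$, cf. \cite{Weyman}. It is a
polynomial algebra on the terms of even degree and an exterior algebra on those of
odd degree. In characteristic zero $\Sym^mC$ is a functorial direct summand of
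$C^{\otimes m}$. Hence $\Sym^m$ preserves quasi-isomorphisms between such
complexes.

\subsection{Even codimension}

The map $\Sym^m\alpha:\Sym^mP\to\OO_V$ has image $I^m$ and is a
quasi-isomorphism over $W$. If $c$ is even, the module $P_{c-1}$ has odd degree
and rank $t$. A nonzero monomial of $\Sym^mP$ therefore contains at most
$\min\{m,t\}$ factors from $P_{c-1}$. All its other factors have degree at most
$c-2$. So its degree is at most $m(c-2)+\min\{m,t\}$, which proves the first case
of theorem \ref{thm:Approximations}.

\subsection{Odd codimension}

Now let $t=1$ and let $c\geq 3$ be odd. Fix a generator $z$ of $F_c$. By
Buchsbaum and Eisenbud \cite[proposition 1.1 and theorem 1.5]{BE}, the complex $F$
carries a graded commutative product with unit $1\in F_0$ which satisfies the
Leibniz rule, and the resulting pairings
\[
  F_r\otimes F_{c-r}\to F_c=\OO_V\cdot z
\]
are perfect near $0$. The product need not be associative, and we will not use
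associativity.

We discard the last term of $P$ and work with the subcomplex
\[
  P':\qquad 0\to P_{c-2}\to\cdots\to P_0 .
\]
For $a\in P'_r$ and $b\in P'_{c-2-r}$ define $\beta(a,b)\in\OO_V$ by
\[
  (-1)^r\,a\cdot b=\beta(a,b)\,z,
\]
and let $\beta$ be zero on all other pairs of homogeneous elements. Since $c-2$ is
odd, $\beta$ is a perfect pairing between the even and the odd part of $P'$. It
satisfies
\begin{eqnarray}
  \beta(b,a) &=& -\beta(a,b), \label{eqn:Skew}\\
  \beta(\partial a,b)+(-1)^r\beta(a,\partial b) &=& 0
  \qquad\textnormal{for } a\in P'_r. \label{eqn:Chain}
\end{eqnarray}
For (\ref{eqn:Skew}) note that one of $a,b$ has even degree in $F$, so that
$ab=ba$, while the signs in the definition of $\beta(a,b)$ and $\beta(b,a)$ are
opposite. In (\ref{eqn:Chain}) only the case $b\in P'_{c-1-r}$ with
$1\leq r\leq c-2$ matters. There $ab\in F_{c+1}=0$, and (\ref{eqn:Chain}) is the
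Leibniz rule $\partial a\cdot b+(-1)^{r+1}a\cdot\partial b=0$.

Choose a homogeneous basis $(x_\mu)$ of the even part of $P'$ and let $(y_\mu)$ be
the basis of the odd part with $\beta(x_\mu,y_\nu)=\delta_{\mu\nu}$. Put
\[
  \eta=\sum_\mu x_\mu y_\mu\in\Sym^2P'.
\]
This element has degree $c-2$.

\begin{lemma}
  The element $\eta$ is a cycle.
\end{lemma}

\begin{proof}
  Write $\partial y_\mu=\sum_\nu M_{\mu\nu}x_\nu$ and
  $\partial x_\mu=\sum_\nu M'_{\mu\nu}y_\nu$. By (\ref{eqn:Skew}) and
  (\ref{eqn:Chain}),
  \begin{eqnarray*}
    M_{\mu\nu} &=& \beta(\partial y_\mu,y_\nu)\;=\;\beta(y_\mu,\partial y_\nu)
      \;=\;-M_{\nu\mu},\\
    M'_{\mu\nu} &=& -\beta(\partial x_\mu,x_\nu)\;=\;\beta(x_\mu,\partial x_\nu)
      \;=\;M'_{\nu\mu}.
  \end{eqnarray*}
  In $\Sym P'$ the $x_\mu$ commute and the $y_\mu$ anticommute. Hence both sums in
  \[
    \partial\eta=\sum_{\mu,\nu}M'_{\mu\nu}\,y_\nu y_\mu
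    +\sum_{\mu,\nu}M_{\mu\nu}\,x_\mu x_\nu
  \]
  vanish.
\end{proof}

We kill this cycle in the manner of Tate \cite{Tate}. Let
\[
  \mathcal S=(\Sym P')[T],\qquad \partial T=\eta,
\]
where $T$ is a polynomial variable of the even degree $c-1$. Give $P'$ the weight
$1$ and $T$ the weight $2$. The differential preserves weights, and the part of
weight $m$ is
\[
  \mathcal S^{(m)}=\bigoplus_{0\leq 2l\leq m}(\Sym^{m-2l}P')\cdot T^l .
\]
Because $c-1\leq2(c-2)$, this complex lives in degrees $0,\dots,m(c-2)$. In
degrees $0$ and $1$ it agrees with $\Sym^mP'$. So $\Sym^m\alpha$ defines a chain
map $\mathcal S^{(m)}\to\OO_V$ with image $I^m$.

\begin{lemma}
  For even $m$ the map $\mathcal S^{(m)}\to\OO_V$ is a quasi-isomorphism over $W$.
  \label{lem:Exact}
\end{lemma}

\begin{proof}
  We work over the local ring $\OO$ of a point of $W$, where $F$ is split exact.
  Choose $w\in P'_0$ with $\alpha(w)=1$. The homology of $P'$ is free on the class
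  of $w$ in degree $0$ and on $\partial z$ in degree $c-2$. The Leibniz rule for
  $w\cdot z=0$ gives $w\cdot\partial z=z$, that is $\beta(w,\partial z)=1$.

  Let $C=\OO u\oplus\OO v$ be the complex with zero differential, with $u$ in
  degree $0$ and $v$ in degree $c-2$. Define $\theta:P'\to C$ by
  \[
    \theta(a)=\alpha(a)\,u\quad\textnormal{on }P'_0,\qquad
    \theta(b)=\beta(w,b)\,v\quad\textnormal{on }P'_{c-2},
  \]
  and by zero in the other degrees. This is a chain map, and by the above it is a
  quasi-isomorphism. Since $w=\sum_\mu\beta(w,y_\mu)x_\mu$, we find
  \[
    (\Sym^2\theta)(\eta)=\sum_{\deg x_\mu=0}\alpha(x_\mu)\,\beta(w,y_\mu)\,uv
    =\alpha(w)\,uv=uv.
  \]
  Thus $\theta$ extends to a map of differential algebras
  \[
    \mathcal S\to(\Sym C)[T]=\OO[u,T]\otimes\Lambda(v),\qquad \partial T=uv.
  \]
  In each weight the degree in $T$ gives a finite filtration of both sides by
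  subcomplexes. On the graded pieces the map is a symmetric power of $\theta$.
  Hence it is a quasi-isomorphism.

  For even $m$, the part of weight $m$ on the right has the basis
  \[
    u^{m-2l}T^l\quad(0\leq l\leq m/2),\qquad
    u^{m-2l+1}vT^{l-1}\quad(1\leq l\leq m/2),
  \]
  and $\partial(u^{m-2l}T^l)=l\,u^{m-2l+1}vT^{l-1}$. Its homology is therefore
  $\OO\cdot u^m$. The map $\mathcal S^{(m)}\to\OO$ factors through this complex
  and sends $u^m$ to $1$.
\end{proof}

Lemma \ref{lem:Exact} gives the third case of theorem \ref{thm:Approximations}.
For odd $m$ we take $\mathcal S^{(m-1)}\otimes P$, which has length
$(m-1)(c-2)+c-1=m(c-2)+1$. This completes the proof of theorem
\ref{thm:Approximations}.

\section{Application to links and Milnor fibers}

\subsection{Two estimates for the Hodge filtration}

Chen, Dirks and Olano \cite{CDO} have recently shown that $\mathrm F_p\HH^q$ lies
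in the image of $\mathcal Ext^q(\OO_V/I^{p+1},\OO_V)$, answering a question from
\cite{MP}. Our first estimate is a consequence of their theorem. We give a direct
proof from (\ref{eqn:HodgeFiltration}) of the form we need.

\begin{lemma}
  If $p\geq 0$ and $I$ has a $(p+1)$-approximation $S$ of length $\lambda$, then
  $\mathrm F_p\HH^q=0$ for all $q\geq\lambda+2$.
  \label{lem:Late}
\end{lemma}

\begin{proof}
  Let $A'\subset A$ be the subcomplex of (\ref{eqn:A}) formed with $\Omega^r_Y$ in
  place of $\Omega^r_Y(\log E)$. Then $R\pi_*A'$ is the $\DD$-module direct image
  of $\omega_Y$. As $\pi$ is proper, there is a trace morphism
  $R\pi_*A'\to\omega_V$, and it is an isomorphism over $W$.

  Let $g\in I^{p+1}$ and let $D$ be a differential operator of order at most $p$.
  By the Leibniz rule, the composition $D\circ g$ lies in $I\cdot\DD_V$. Moreover
  \[
    I\cdot\Omega^r_Y(\log E)\subset\Omega^r_Y(\log E)(-E)\subset\Omega^r_Y.
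  \]
  So right multiplication by $g$ maps $A_p$ into $A'$. The differential of $A$ is
  linear for the right $\pi^{-1}\OO_V$-structure. Composing with $S\to I^{p+1}$ we
  thus obtain a chain map
  \[
    A_p\otimes_{\pi^{-1}\OO_V}\pi^{-1}S\to A'.
  \]
  We push it forward and apply the trace. Since $S$ is a finite free complex, the
  result is a morphism
  \[
    \varphi:R\pi_*A_p\to\mathcal Hom(S,\omega_V)
  \]
  in the derived category of $\OO_V$-modules.

  Over $W$ we have $A'=A$, and $S\to\OO_V$ is a quasi-isomorphism. Hence
  $\varphi|_W$ is the natural map $(R\pi_*A_p)|_W\to\omega_W$ followed by an
  isomorphism. By naturality of $\mathrm{id}\to Rj_*j^*$, the map
  $R\pi_*A_p\to Rj_*\omega_W$ therefore factors through $\varphi$. But
  $\mathcal Hom(S,\omega_V)$ has no cohomology in degree $q-1>\lambda$. The claim
  follows from (\ref{eqn:HodgeFiltration}).
\end{proof}

The second estimate rests on a bound for the weights of $\QQ_X^H$ which can be
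found in the work of Park and Popa \cite{ParkPopa}. We include its short proof.

\begin{lemma}
  Let $X$ have pure codimension $c$ and let $q>c$. If $\HH^q\neq0$, then
  $\mathrm F_p\HH^q\neq0$ for $p=\lfloor(N-q-1)/2\rfloor$.
  \label{lem:Early}
\end{lemma}

\begin{proof}
  Let $Q$ be the cone of the natural morphism $\QQ_X^H\to\IC_X^H[-n]$, whose
  target is pure of weight $0$. At every point this morphism is injective on the
  cohomology of the stalks, since it sends $1$ to a nonzero class. So the stalk
  cohomology of $Q$ is a quotient of that of $\IC^H_X[-n]$. Upper bounds for
  weights can be checked on stalks \cite[\S4.6]{Saito}, and thus $Q$ has weights
  $\leq0$. For $r<n$ it follows that the mixed Hodge module
  $H^r(\QQ^H_X)\cong H^{r-1}(Q)$ has weights $\leq r-1$. We apply this to $r=N-q$.
  By duality
  \[
    H^q(i^!\QQ_V^H[N])\cong\mathbb D\bigl(H^{N-q}\QQ_X^H\bigr)(-N),
  \]
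  so that $\HH^q$ has weights $\geq N+q+1$.

  Let $M$ be a simple subquotient of the mixed Hodge module $\HH^q$, and let $s$
  be the dimension of its support. On a dense open subset of the support, $M$ is
  given by a nonzero variation of Hodge structures of weight at least $N+q+1-s$.
  By Hodge symmetry this variation has a nonzero component of type $(a,b)$ with
  \[
    a\geq\Bigl\lceil\frac{N+q+1-s}{2}\Bigr\rceil .
  \]
  The associated filtered $\DD$-module on the support has $\mathrm F_{-a}\neq0$.
  The direct image to $V$ raises the index of the first nonzero step by the
  codimension $N-s$. Hence $\mathrm F_{N-s-a}M\neq0$, and
  \[
    N-s-a\leq\Bigl\lfloor\frac{N-s-q-1}{2}\Bigr\rfloor\leq p .
  \]
  Morphisms of mixed Hodge modules are strict for the Hodge filtration. So
  $\mathrm F_pM$ is a subquotient of $\mathrm F_p\HH^q$, which is therefore
  nonzero.
\end{proof}

\subsection{The link}

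\begin{proof}{(of theorem \ref{thm:Main})}
  Near $0$ the scheme $X$ has pure codimension $c$. We first show that $\HH^q=0$
  for $q=N-k-1$. Condition (\ref{eqn:Condition}) implies $k\leq n-2$, so $q>c$. By
  theorem \ref{thm:Approximations} there is a $(p+1)$-approximation of length
  \[
    \lambda=(p+1)(c-2)+e,
  \]
  and (\ref{eqn:Condition}) gives
  \[
    \lambda+2=c+p(c-2)+e\leq c+n-1-k=q.
  \]
  So $\mathrm F_p\HH^q=0$ by lemma \ref{lem:Late}. Since
  $p=\lfloor(N-q-1)/2\rfloor$, lemma \ref{lem:Early} yields $\HH^q=0$.

  The left hand side of (\ref{eqn:Condition}) is a nondecreasing function of $k$,
  because $e$ drops by at most $1$ when $k$ grows by $1$. Hence the same argument
  applies to all smaller $k\geq0$ and gives $\HH^q=0$ for $N-k-1\leq q\leq N-1$.
  Also $\HH^N=0$, by lemma \ref{lem:Early} and $\mathrm F_{-1}\HH^N=0$. Thus
  $\lcd(X,0)\leq N-k-2$.

  By (\ref{eqn:Ogus}) this means $\QQ_X\in{}^pD^{\geq k+2}$. In particular
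  \[
    \tilde H^r(K;\QQ)\cong H^{r+1}_{\{0\}}(X;\QQ)=0\qquad\textnormal{for } r\leq k.
    \qedhere
  \]
\end{proof}

\begin{proof}{(of corollary \ref{cor:lcd})}
  For $t=1$ we have $e\leq1$. So (\ref{eqn:Condition}) holds for $k=2p$ if
  $pc\leq n-2$, and for $k=2p+1$ if $pc\leq n-3$. These are
  $\lfloor(n-2)/c\rfloor+\lfloor(n-3)/c\rfloor+2$ distinct values of $k\geq 0$.
  The largest of them is therefore at least
  $\lfloor(n-2)/c\rfloor+\lfloor(n-3)/c\rfloor+1$. Now apply theorem
  \ref{thm:Main} and substitute $n=N-c$.
\end{proof}

\begin{proof}{(of corollary \ref{cor:Functions})}
  We have seen that $\QQ_X\in{}^pD^{\geq k+2}$. The shifted vanishing cycle
  functor $\phi_f[-1]$ is exact for the perverse $t$-structure, see \cite{Dimca}.
  So $\phi_f\QQ_X[-1]$ lies in ${}^pD^{\geq k+2}$. Its support has dimension at
  most $\sigma$, and hence its stalks vanish in degrees less than $k+2-\sigma$.
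  The stalk at $0$ in degree $r+1$ is the reduced cohomology of the Milnor fiber
  in degree $r$.
\end{proof}

\subsection{Divisors and the vertical cycle}

To pass from rational to integer coefficients in degree $2$ we use two classical
arguments.

\begin{lemma}
  Let $(X,0)$ be Cohen-Macaulay of dimension $n\geq4$. Then the first Chern class
  is an isomorphism $\Pic(U)\cong H^2(U;\ZZ)$. If moreover $X$ is normal and
  $n\geq c+2$, then this group is torsion free.
  \label{lem:Pic}
\end{lemma}

\begin{proof}
  As $\OO_{X,0}$ has depth at least $4$, the groups $H^1(U,\OO_U)$ and
  $H^2(U,\OO_U)$ vanish. The first claim follows from the exponential sequence.

  For the second claim it suffices to show that every connected finite covering of
  $U$ is trivial, for then $H_1(U;\ZZ)=0$. Such a covering extends to a finite map
  from a normal germ $(X',0)$ of dimension $n$. The germ $X'\times_VX'$ is cut out
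  of the irreducible germ $X'\times X'$ by $N$ equations, and $2n-N\geq2$. By
  Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} it stays connected
  when the origin is removed. Outside the origin the diagonal is open and closed in
  it, since $X'\to V$ is unramified there. Hence the covering has degree $1$.
\end{proof}

\begin{proof}{(of corollary \ref{cor:Factorial})}
  For $t=1$ and $k=2$, condition (\ref{eqn:Condition}) reads $n\geq c+2$ for even
  $c$ and $n\geq c+1$ for odd $c$. In both cases $n\geq4$. So the first part
  follows from theorem \ref{thm:Main} and lemma \ref{lem:Pic}.

  For the second part we may assume that the variety $X$ is affine. Let $D$ be a
  Weil divisor and suppose that the locus $\Sigma$ where it is not Cartier is
  nonempty. By assumption $\Sigma$ has codimension at least $c+2$ in $X$. Cut $X$
  and its ambient space with $\dim\Sigma$ general hyperplanes. We obtain a normal
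  Gorenstein variety $X'$ of dimension at least $c+2$ and of codimension $c$ in a
  smooth variety, which meets $\Sigma$ in a nonempty finite set. The restriction
  of $\OO_X(D)$ to $X'$ is reflexive, and it is invertible outside this set. By the
  first part it is invertible everywhere. By Nakayama's lemma $\OO_X(D)$ is then
  invertible at the points of $X'\cap\Sigma$, a contradiction.

  For the third part let $X$ be the affine cone over $Z$, so that $n=d+1$. Let
  $d\geq c+1$ and let $\mathcal L$ be a line bundle on $Z$. By the first part the
  reflexive graded module $\bigoplus_rH^0(Z,\mathcal L(r))$ is free at the vertex.
  So it is free, and $\mathcal L$ is a power of $\OO_Z(1)$. The claim on $b_2$
  follows from $H^2(K;\QQ)=0$ and the Gysin sequence of the circle bundle
  $K\to Z$.
\end{proof}

\begin{proof}{(of theorem \ref{thm:Vertical})}
  Let $f:(X,0)\to(\CC,0)$ be the smoothing. Its total space has dimension $n=d+1$,
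  codimension $c$ and type $t$. The second part is corollary \ref{cor:Functions}
  with $p=1$ and $\sigma=0$.

  For the first part let $d>c$. Then $d\geq3$ and $n\geq c+2$, and $X$ is normal.
  The link $K$ of $X$ is a closed oriented manifold of dimension $2d+1$ with an
  open book decomposition whose page is $X_\varepsilon$, see \cite{Hamm}. The
  complement of a closed page is homotopy equivalent to the interior of
  $X_\varepsilon$, a Stein manifold of dimension $d$. By duality
  \[
    H^r(K,X_\varepsilon;\ZZ)\cong H_{2d+1-r}(X_\varepsilon;\ZZ)=0
    \qquad\textnormal{for } r\leq d.
  \]
  Together with lemma \ref{lem:Pic} this shows that restriction and the first
  Chern class give an isomorphism of torsion free groups
  \begin{equation}
    \Pic(U)\cong H^2(X_\varepsilon;\ZZ).
    \label{eqn:PicMilnor}
  \end{equation}
  If $d\geq c+2$, these groups have rank zero by (\ref{eqn:GS}). If $d=c+1$ and
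  $t=1$, they have rank zero by the second part. In both cases they vanish.

  It remains to treat $d=c+1$ and $t\geq2$. The module $\omega_X$ is reflexive and
  not free, so $\omega_X|_U$ is a nonzero element of $\Pic(U)$. By
  (\ref{eqn:PicMilnor}) and (\ref{eqn:L}) the class $c_1(L^*\OO(1))$ has infinite
  order in $H^2(X_\varepsilon;\ZZ)$. Hence it has nonzero degree on some $2$-cycle,
  and this cycle is vertical.
\end{proof}

\vspace{0.5cm}
We end with the cases in which (\ref{eqn:Condition}) is known to be optimal.

For $c=2$ it is optimal for every type. The maximal minors of a generic
$(t+1)\times t$ matrix with $t\geq2$ have $n=t^2+t-2$. Theorem \ref{thm:Main}
applies with $k=t^2-3$ and gives $\lcd\leq t+1$, which is the exact value
\cite{BS}.

For $t=1$ and $k=2$ it is optimal in every odd codimension. Let $c\geq4$ and let
$Z'\subset\PP^{c-1}$ be a smooth hypersurface of degree $c-2$. The Segre product
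\[
  Z=\PP^1\times Z'\subset\PP^{2c-1}
\]
has canonical bundle $\OO_Z(-2)$. By the K\"unneth formula it is projectively
normal and the sheaves $\OO_Z(r)$ have no intermediate cohomology. So the cone over
$Z$ is an isolated Gorenstein singularity with $n=c$ and $H^2(K;\QQ)\neq0$. For
$c=3$ the cone over the del Pezzo surface of degree $5$ has these properties. For
even $c$ the same examples show that the bound for $k=2$ is off by at most one. For
$c=4$ it is optimal, because the cone over $\PP^2\times\PP^2$ is Gorenstein with
$n=5$. This cone also shows that the distinction between even and odd codimension
cannot be dropped. Finally, the cone over the Grassmannian
$\operatorname{Gr}(2,5)$ has $c=3$, $n=7$ and $H^4(K;\QQ)\neq0$, while
(\ref{eqn:Condition}) with $k=4$ holds for $n\geq8$.

Several questions remain. We do not know whether the slope $c-2$ in
(\ref{eqn:Condition}) is optimal for $c\geq 4$ and large $k$, nor whether a bound
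with this slope holds for odd $c$ and fixed $t\geq2$, where the cycle $\eta$ is not
available. Theorem \ref{thm:Vertical} decides the existence of a vertical cycle
but does not compute $b_2$. The result of \cite{Zach16} suggests that
$b_2(X_\varepsilon)=1$ whenever $d=c+1$ and $t\geq2$.

\begin{thebibliography}{99}

\bibitem{Artin} M. Artin, \textit{Algebraic approximation of structures over
complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.

\bibitem{Barth} W. Barth, \textit{Transplanting cohomology classes in
complex-projective space}, Amer. J. Math. 92 (1970), 951--967.

\bibitem{BoffiSanchez} G. Boffi, R. S\'anchez, \textit{On the resolutions of the
powers of the Pfaffian ideal}, J. Algebra 152 (1992), 463--491.

\bibitem{BS} W. Bruns, R. Schw\"anzl, \textit{The number of equations defining a
determinantal variety}, Bull. London Math. Soc. 22 (1990), 439--445.

\bibitem{BE} D. Buchsbaum, D. Eisenbud, \textit{Algebra structures for finite free
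resolutions, and some structure theorems for ideals of codimension 3}, Amer. J.
Math. 99 (1977), 447--485.

\bibitem{CDO} Q. Chen, B. Dirks, S. Olano, \textit{Filtrations on local cohomology
and injectivity theorems}, arXiv:2609.16196.

\bibitem{DT} H. Dao, S. Takagi, \textit{On the relationship between depth and
cohomological dimension}, Compos. Math. 152 (2016), 876--888.

\bibitem{Dimca} A. Dimca, \textit{Sheaves in topology}, Springer, 2004.

\bibitem{Faltings} G. Faltings, \textit{\"Uber lokale Kohomologiegruppen hoher
Ordnung}, J. Reine Angew. Math. 313 (1980), 43--51.

\bibitem{GS} G.-M. Greuel, J. Steenbrink, \textit{On the topology of smoothable
singularities}, Proc. Sympos. Pure Math. 40, Part 1 (1983), 535--545.

\bibitem{SGA2} A. Grothendieck, \textit{Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)},
North-Holland, 1968.

\bibitem{Hamm} H. Hamm, \textit{Lokale topologische Eigenschaften komplexer
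R\"aume}, Math. Ann. 191 (1971), 235--252.

\bibitem{HO} R. Hartshorne, A. Ogus, \textit{On the factoriality of local rings of
small embedding codimension}, Comm. Algebra 1 (1974), 415--437.

\bibitem{HL} C. Huneke, G. Lyubeznik, \textit{On the vanishing of local cohomology
modules}, Invent. Math. 102 (1990), 73--93.

\bibitem{KU} A. Kustin, B. Ulrich, \textit{A family of complexes associated to an
almost alternating map, with applications to residual intersections}, Mem. Amer.
Math. Soc. 95 (1992), no. 461.

\bibitem{Larsen} M. Larsen, \textit{On the topology of complex projective
manifolds}, Invent. Math. 19 (1973), 251--260.

\bibitem{MP} M. Musta\c t\u a, M. Popa, \textit{Hodge filtration on local
cohomology, Du Bois complex, and local cohomological dimension}, Forum Math. Pi 10
(2022), e22; arXiv:2108.05192.

\bibitem{Ogus} A. Ogus, \textit{Local cohomological dimension of algebraic
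varieties}, Ann. of Math. 98 (1973), 327--365.

\bibitem{ParkPopa} S. G. Park, M. Popa, \textit{Hodge symmetry and Lefschetz
theorems for singular varieties}, arXiv:2410.15638.

\bibitem{Saito} M. Saito, \textit{Mixed Hodge modules}, Publ. RIMS 26 (1990),
221--333.

\bibitem{Tate} J. Tate, \textit{Homology of Noetherian rings and local rings},
Illinois J. Math. 1 (1957), 14--27.

\bibitem{Varbaro} M. Varbaro, \textit{Cohomological and projective dimensions},
Compos. Math. 149 (2013), 1203--1210.

\bibitem{Weyman} J. Weyman, \textit{Resolutions of the exterior and symmetric
powers of a module}, J. Algebra 58 (1979), 333--341.

\bibitem{Zach16} M. Zach, \textit{Vanishing cycles of smoothable isolated
Cohen-Macaulay codimension 2 singularities of type 2}, arXiv preprint, July 2016.

\bibitem{Zach18} M. Zach, \textit{Bouquet decomposition for determinantal Milnor
fibers}, arXiv:1804.02220.

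\end{thebibliography}

\end{document}
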